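# Relative Langlands duality for the geometric Weil representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a hyperspherical, anomaly-free symplectic representation of a reductive group $G$. We prove that the spherical part of the geometric Weil category of Lafforgue and Lysenko is equivalent, compatibly with Hecke functors, to the category of equivariant perfect complexes on a hyperspherical variety for the dual group. This is the local unramified duality predicted by Ben-Zvi, Sakellaridis and Venkatesh. The proof uses no classification. We identify the dual variety for all dual pairs $(\mathrm{Sp}_{2n},\mathrm{SO}_{2m})$, and for the triple product, exterior cube, half-spin and $E_7$ representations.

## 1. Introduction

Let $k=\bar{\mathbb F}_p$ with $p$ odd, $\mathcal O=k[[t]]$ and $F=k((t))$. Sheaves and dual groups are taken over $E=\bar{\mathbb Q}_\ell$. Let $M$ be a symplectic representation of a connected reductive group $G$ with maximal torus $T$.

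Lafforgue and Lysenko [LL] geometrized the Weil representation attached to $M(F)$ in order to prove Langlands functoriality for the theta correspondence. Let $\mathcal C$ be the $G(\mathcal O)$-equivariant derived version of their category. It contains the theta sheaf $\theta$ and carries Hecke functors. The basic problem is to describe $\mathcal C$ in terms of the dual group $\check G$.

Relative Langlands duality [BZSV, Conjecture 7.5.1], in the non-polarized form discussed in [BDFRT, BFKT, Me], predicts an answer when $M$ is *hyperspherical* and *anomaly-free*. For a complex symplectic representation these conditions mean:

- $M$ is multiplicity free (its invariant functions Poisson commute), and its generic stabilizer is connected;
- if $\pm\nu_j$ are the weights of $M$, then $\sum_j\nu_j$ is congruent modulo $2X^*(T)$ to a character $\eta$ of $G$.

The prediction is that $\mathcal C$ is the category of equivariant perfect complexes on a hyperspherical $\check G$-variety. This means a graded smooth affine symplectic Hamiltonian variety whose invariant rational functions Poisson commute, whose generic stabilizer is connected, whose moment image meets the nilpotent cone, and whose grading is neutral [BZSV, §3.5]. Neutrality is recalled in §7.4.

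**Previous results.** Lysenko [Ly] proved the Hecke property of $\theta$ for $(\mathrm{Sp}_{2n},\mathrm{SO}_{2m})$. The whole category has been described in individual families, in various sheaf theories:

- for $(\mathrm{GL}_n,\mathrm{GL}_m)$ by Fu [Fu];
- for the anomalous pair $(\mathrm{Sp}_{2n},\mathrm{SO}_{2n+1})$ by Braverman, Finkelberg, Kazhdan and Travkin [BFKT], following unpublished work of T.-H. Chen and J. Wang;
- for $(\mathrm{Sp}_{2n},\mathrm{SO}_{2n})$ by Mezer [Me], who announces that his method extends to unequal ranks.

These proofs match an Ext algebra with a dual variety known in advance, as does recent work on symmetric spaces such as [CDMN]. For general $M$ a candidate dual scheme is defined in [BDFRT], and conjectural duals are tabulated in [MWZ]. To my knowledge it was not known in general that $\theta$ generates $\mathcal C$, or that the candidate is smooth or symplectic.

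**Results.** We regard a graded algebra $A$ as a dg algebra with zero differential. "Commutative" is meant in the ordinary sense, without signs. We write $\mathrm{Perf}^{\check G}(A)$ for the thick subcategory of equivariant dg modules generated by the $V\otimes A$ with $V\in\mathrm{Rep}\,\check G$.

**Theorem A.** *Let $(G,M)$ be hyperspherical and anomaly-free. For all but finitely many $p$, the following hold for its reduction to $k$.*

1. *There are a hyperspherical $\check G$-variety $\check M$, of dimension $\dim G+\operatorname{rk}G$ and with trivial generic stabilizer, and an equivalence*
$$\mathcal C\simeq\mathrm{Perf}^{\check G}(E[\check M]).$$
*It sends $\theta$ to the structure sheaf. Under derived Satake, Hecke functors become tensor product through the moment map.*

2. *There are a connected reductive subgroup $H\subset\check G$, an $\mathfrak{sl}_2$-triple $(e,h,f)$ commuting with $H$, and a symplectic representation $S$ of $H$ such that*
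$$\check M=\check G\times^HN^*,\qquad N=S\oplus\check{\mathfrak g}_e/\mathfrak h,\qquad \mathcal C\simeq\mathrm{Perf}^H(\operatorname{Sym}N).$$
*Here $S$ has degree $1$, and vectors of $h$-weight $w$ in $\check{\mathfrak g}_e/\mathfrak h$ have degree $w+2$.*

3. *The semisimple perverse sheaves in $\mathcal C$ form a category equivalent to $\mathrm{Rep}\,H$. Writing $\mathrm{IC}_W$ for the sheaf attached to $W$, and $V_i$ for the $h$-eigenspaces of $V$,*
$$\operatorname{Ext}^*(\mathrm{IC}_W,\mathrm{IC}_{W'})=\operatorname{Hom}_H(W,W'\otimes\operatorname{Sym}N),\qquad V*\mathrm{IC}_W\simeq\bigoplus_i\mathrm{IC}_{V_i\otimes W}[-i].$$

4. *Let the torus $\check T_M\subset\check T$ and the Levi subgroup $L\subset G$ be given by Knop's algorithm (§3.1). Up to conjugacy, $\check T_M$ is a maximal torus of $H$, and $e$ is a principal nilpotent of $\check L$.*

**Theorem B.**

1. *Let $G=\mathrm{Sp}_{2n}\times\mathrm{SO}_{2m}$ act on $k^{2n}\otimes k^{2m}$, for any $m,n\ge1$ and any odd $p$. Write $\{2m,2n+1\}=\{b,\,b+2d+1\}$ with $d\ge 0$. Then $H=\mathrm{SO}_b$ and $S=0$. The variety $\check M$ is the product of $\mathrm{SO}_{b+2d+1}$ and the Slodowy slice of Jordan type $(2d+1,1^b)$, and*
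$$\mathcal C\simeq\mathrm{Perf}^{\mathrm{SO}_b}\operatorname{Sym}\Big(\mathfrak{so}_b[-2]\oplus E^b[-2d-2]\oplus\bigoplus_{i=1}^dE[-4i]\Big).$$

2. *Let $(G,M)$ be $(\mathrm{SL}_2^3,\,2\otimes2\otimes2)$, $(\mathrm{SL}_6,\wedge^3)$, $(\mathrm{Spin}_{12},32)$ or $(E_7^{sc},56)$, with $p$ large. Then $H=\mathrm{PGL}_2$ and $S=0$, and $e$ has type $0$, $2A_2$, $A_5$ or $E_6$ respectively.*

These are the duals predicted in [FU, GW, MWZ].

We work with $\ell$-adic sheaves, as in [LL]. We do not treat anomalous representations, or hyperspherical varieties other than vector spaces. Beyond Theorem A(4) and Theorem B, we do not compare $(H,S)$ with the conjectural tables.

**Method.** The use of an Ext algebra, purity and localization follows [BF, BFKT, Me]. The main new point is smoothness. A uniform bound on the perverse amplitude of extensions from orbits forces every minimal relation of the Ext algebra to have degree $2$. The Poisson bracket then excludes such relations. Generation comes from Knop's local structure theorem and a trace argument.

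## 2. The spherical Weil category

The space $M^{(n)}=t^{-n}M(\mathcal O)/t^nM(\mathcal O)$ is symplectic for the residue form. For a Lagrangian $\Lambda\subset M^{(n)}$, consider bounded constructible complexes on the Heisenberg group $M^{(n)}\times\mathbb A^1$ that are left equivariant under $\Lambda\times\mathbb A^1$ against the Artin–Schreier sheaf of the centre. We call them *twisted complexes* on $M^{(n)}/\Lambda$.

By [LL, Theorem 1 and §3.5], canonical intertwining functors identify these categories for all $\Lambda$, once square roots of determinant lines are chosen. These functors are transitive, are equivariant for the symplectic group, exist in families, and commute with right translations. Locally they are composites of Fourier transforms, so they preserve perversity and purity. They are compatible with increasing $n$ [LL, Propositions 2 and 3]. The union over $n$ is the Weil category.

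The Lagrangian $M(\mathcal O)$ gives the *lattice model*: twisted complexes with finite-dimensional support on $Y=M(F)/M(\mathcal O)$. The category $\mathcal C$ is the $G(\mathcal O)$-equivariant version, with its usual dg enhancement, and $\theta$ is the skyscraper at $0$. An object has *level* $\le m$ if it is supported on $t^{-m}M(\mathcal O)/M(\mathcal O)$. Equivalently, it is invariant under right translation by $t^mM(\mathcal O)$.

The complement $t^{-1}M[t^{-1}]$ identifies twisted complexes on $Y$ with ordinary ones. This identification respects $G$ and the loop rotation $v(t)\mapsto s\,v(s^2t)$, whose weights on $Y$ are all negative.

To let $G(F)$ act we need a square root $\mathcal L$ of the central extension $\det(M(\mathcal O):gM(\mathcal O))$ [LL, §5.4]. Put
$$\kappa(\lambda,\mu)=\sum_j\langle\nu_j,\lambda\rangle\langle\nu_j,\mu\rangle .$$
The determinant extension comes, through the tame symbol, from the $K_2$-extension with quadratic form $\kappa(\lambda,\lambda)$. Over $k$, isomorphism classes of $K_2$-extensions correspond to Weyl-invariant integral quadratic forms [BD]. The form $\frac12(\kappa(\lambda,\lambda)-\langle\eta,\lambda\rangle^2)$ is integral. Let $\mathcal L$ be the product of the corresponding extension and the pullback under $\eta$ of the determinant extension of $F^\times$.

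Then $\mathcal L$ is a square root as required, split over $G(\mathcal O)$; compare [BDFRT, BZSV]. The commutator of $t^\lambda$ and $t^\mu$ in $\mathcal L$ is
$$(-1)^{\kappa(\lambda,\mu)-\langle\eta,\lambda\rangle\langle\eta,\mu\rangle}.\tag{1}$$
After replacing the rotation group by a double cover, these choices are rotation equivariant.

For $\mathcal F\in D_{G(\mathcal O)}(\mathrm{Gr}_G)$ and $K\in\mathcal C$, let $\mathcal F\tilde\boxtimes K$ be the complex on $\mathrm{Gr}_G\times Y$ with fibre $\mathcal F_g\otimes gK$ over $g$. Its direct image to $Y$ is $\mathcal F*K$. If $\mathcal F$ and $K$ are perverse and pure, so is $\mathcal F\tilde\boxtimes K$. The projection is projective on its support, so the decomposition theorem and relative hard Lefschetz [BBD] apply to $\mathcal F*K$.

We write $V*K$ when $\mathcal F$ is the Satake sheaf of $V$. The associativity constraint of the action may be multiplied by a $2$-cocycle $\pi_1(G)^2\to\{\pm1\}$ without changing the functors. We fix this parity convention in §4.

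## 3. Simple objects

### 3.1. Knop's algorithm

Fix a Borel subgroup containing $T$, and work first over $\mathbb C$. We recall the following from [Kn1, Kn2].

Put $L_0=G$ and $M_0=M$. Suppose that $M_{i-1}$ is not a (possibly empty) sum of standard representations of distinct symplectic factors of $L_{i-1}$. Then it has a highest weight vector $v_i$, of weight $\chi_i$, such that
$$U_i=\mathbb Cv_i+\operatorname{Lie}(L_{i-1})v_i$$
is isotropic. Let $P_i=L_iP_i^u\subset L_{i-1}$ be the stabilizer of the line through $v_i$. Write $M_{i-1}=U_i\oplus M_i\oplus U_i^*$ as a symplectic $L_i$-module. The procedure stops after $r$ steps, and we put $L=L_r$.

Knop proves that $M$ is multiplicity free if and only if the $\chi_i$ are linearly independent. In that case the invariants of $M$ are integral over those pulled back by the moment map. If $M_r=0$, the generic stabilizer is the common kernel of the $\chi_i$ in $L$.

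Under our hypotheses $M_r=0$. Otherwise, let $\alpha$ be a long root of a symplectic factor acting on $M_r$. The sum of the weights of each $U_i$ is a character of $L$. So $\langle\sum\nu_j,\alpha^\vee\rangle$ is odd, whereas $\langle\eta,\alpha^\vee\rangle=0$.

Also $M^T=0$. Indeed, the moment map vanishes at a $T$-fixed vector, so all invariants of positive degree vanish there. Such a vector has a closed orbit, so it is zero.

Thus the following properties hold. They persist modulo all but finitely many $p$, and they are our only conditions on the odd prime $p$.

- **(K1)** $M_r=0$, $M^T=0$, and $\chi_1,\dots,\chi_r$ are part of a basis of $X^*(T)$.
- **(K2)** $U_i$ is $P_i$-stable and lies in the span of $L_{i-1}v_i$.
- **(K3)** Let $v_i^*\in U_i^*$ be the $L_i$-eigenvector with $v_i^*(v_i)=1$. Its orbit map $P_i^u\to\{y\in U_i^*:y(v_i)=1\}$ is an isomorphism.

For (K3), the differential is bijective because $\langle\chi_i,\alpha^\vee\rangle\ne0$ for the roots $\alpha$ of $P_i^u$. The orbit is closed because $P_i^u$ is unipotent. The stabilizer is finite and normalized by $T$, hence trivial.

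Let $G_i\subset L_i$ be the common kernel of $\chi_1,\dots,\chi_i$. It is connected by (K1). For $\lambda\in X_*(T)$ put $\bar\lambda=(\langle\chi_i,\lambda\rangle)_i\in\mathbb Z^r$. The map $\lambda\mapsto\bar\lambda$ is surjective. It is dual to a subtorus $\check T_M\subset\check T$, central in $\check L$. We order $\mathbb Z^r$ lexicographically.

### 3.2. Labels

**Lemma 1.** *There is an injection $K\mapsto a(K)\in\mathbb Z^r$ on isomorphism classes of simple perverse sheaves in $\mathcal C$, with $a(\theta)=0$. If $K$ has level $\le m$, the entries of $a(K)$ lie in $[-m,m]$.*

*Proof.* Let $a$ be the least integer such that $K$ is invariant under right translation by $t^a\mathcal Ov_1$. Clearly $a\le m$. Two subspaces leaving $K$ invariant are orthogonal, since the centre acts nontrivially. Hence $a\ge-m$. By $G$-equivariance and (K2), $K$ is invariant under $t^aU_1(\mathcal O)$.

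Take $n>m$ and use the $P_1(\mathcal O)$-stable Lagrangian which is the image of $t^{-n}U_1(\mathcal O)\oplus M_1(\mathcal O)$ in $M^{(n)}$. In this *mixed model*, $K$ is a family of objects of the Weil category of $M_1$, parametrized by $y\in t^{-n}U_1^*(\mathcal O)/t^nU_1^*(\mathcal O)$.

Translation by $u\in U_1(F)$ acts through the character $\operatorname{Res}y(u)$. So $K$ is supported over $t^{-a}U_1^*(\mathcal O)$. By minimality of $a$, it is nonzero over the open subset where $y(v_1)\in t^{-a}\mathcal O^\times$.

By (K1) and (K3), $P_1(\mathcal O)$ acts transitively on this open subset. The stabilizer of $t^{-a}v_1^*$ is the preimage of $G_1(\mathcal O/t^{n+a})$, which is connected. Hence the fibre of $K$ at this point is a shift of a simple $G_1(\mathcal O)$-equivariant perverse sheaf $K'$ for $M_1$, again of level $\le m$. The pair $(a,K')$ determines $K$, by equivariance and intermediate extension.

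Repeat with $(G_1,M_1,K')$, and so on. Since $M_r=0$ and $G_r$ is connected, there is just one simple object at the last stage. Let $a(K)$ be the resulting sequence of integers. ∎

Call a $G(\mathcal O)$-orbit in $Y$ *relevant* if it supports a nonzero equivariant twisted complex. Every relevant orbit gives a simple object, so there are finitely many relevant orbits at each level. Therefore every simple object is an intermediate extension from a single orbit.

On that orbit it is a constituent of the direct image of an Artin–Schreier sheaf under the orbit map. So it is pure over some finite field. Fix a field $\mathbb F_q$ over which all our choices are defined. Labels are Frobenius invariant, so every simple object has a Weil structure of weight $0$ over $\mathbb F_q$. In particular, Hecke functors send simple objects to semisimple complexes.

### 3.3. Hecke functors translate labels

**Lemma 2.** *Let $K$ be simple and let $V$ be irreducible of highest weight $\lambda$. Then $V*K$ contains a shift of a simple object with label $a(K)+\bar\lambda$.*

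*Proof.* We use traces of Frobenius, so in this proof $F=\mathbb F_q((t))$ and $E\cong\mathbb C$. The geometric action gives a unitary Weil representation of $G(F)$ on a space $\mathcal S_0$. The functor $V*$ gives the Hecke operator with Satake transform $V$, up to the sign $(-1)^{\langle2\rho,\lambda\rangle}$.

In the mixed model, $\mathcal S_{i-1}$ is the space of Schwartz functions $U_i^*(F)\to\mathcal S_i$. Here $\mathcal S_i$ is a unitary Weil representation of $L_i(F)$ attached to $M_i$, and
$$(l\phi)(y)=|\det(l|U_i)|^{1/2}\;l\cdot\phi(l^{-1}y).$$
The group $L(F)$ acts on $\mathcal S_r=\mathbb C$ by a unitary character $\zeta$. Define
$$\beta_i:\mathcal S_{i-1}\to\mathcal S_i,\qquad\beta_i(\phi)=\int_{P_i^u(F)}(u\phi)(v_i^*)\,du .$$
The integrand has compact support by (K3). If $l\in L_i(F)$ and $\chi_i(l)=1$, then $|\det(l|U_i)|=\delta_{P_i}(l)^{-1}$. Hence $\beta_i(l\phi)=\delta_{P_i}(l)^{1/2}\,l\,\beta_i(\phi)$.

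Put $\beta=\beta_r\cdots\beta_1$ and $\delta=\prod_i\delta_{P_i}$. The functional $\beta$ is invariant under the unipotent radical of the Borel subgroup. It transforms under $(T\cap G_r)(F)$ by $\delta^{1/2}\zeta$. For spherical $\phi$ we therefore have a well-defined formal series
$$J(\phi)=\sum_{\bar\mu\in\mathbb Z^r}(\delta^{1/2}\zeta)(t^\mu)\,\beta(t^{-\mu}\phi)\,z^{\bar\mu}.$$
The Iwasawa decomposition and the definition of the Satake transform give
$$J(V*\phi)=\Big(\sum_\mu\dim V(\mu)\,(-1)^{\langle2\rho,\mu\rangle}\zeta(t^\mu)\,q^{\langle\rho_L,\mu\rangle}z^{\bar\mu}\Big)J(\phi),\tag{2}$$
where $V(\mu)$ is the weight space. The largest exponent in the bracket is $\bar\lambda$. The weights contributing to it differ from $\lambda$ by sums of coroots of $L$, on which the sign and $\zeta$ are trivial. So its coefficient is nonzero.

Let $\phi_K$ be the trace function of $K$, and let $(a,K')$ be as in Lemma 1. The support condition shows that $\beta_1(t^{-\mu}\phi_K)=0$ if $\langle\chi_1,\mu\rangle>a$. Suppose $\langle\chi_1,\mu\rangle=a$. After conjugating by $t^\mu$, only $P_1^u(\mathcal O)$ contributes to the integral, by (K3). So the integral is a nonzero multiple of $t^{-\mu}\phi_{K'}$. By induction,
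$$J(\phi_K)\text{ has largest exponent }a(K).\tag{3}$$

Thus $J(V*\phi_K)$ has largest exponent $a(K)+\bar\lambda$. It is a linear combination of the series attached to the simple constituents of $V*K$. These have distinct largest exponents, so one of them has largest exponent $a(K)+\bar\lambda$. ∎

## 4. The Ext algebra

Define the graded $\check G$-algebra
$$A=\bigoplus_{V\in\operatorname{Irr}\check G}\operatorname{Ext}^*(\theta,V*\theta)\otimes V^*,$$
with product given by composition. Rigidity of $\mathrm{Rep}\,\check G$ gives
$$\operatorname{Ext}^*(V*\theta,V'*\theta)=(\operatorname{Hom}(V,V')\otimes A)^{\check G}.\tag{4}$$
Adding equivariance for loop rotation gives an $E[\hbar]$-algebra $A_\hbar$. The action of the derived Satake category gives a map $\operatorname{Sym}(\check{\mathfrak g}[-2])\to A$.

Put $Z=H_G^*(\mathrm{pt})=A^{\check G}$. Write $H_T^*(\mathrm{pt})=E[\mathfrak t]$, and let $\mathbb K$ be its fraction field.

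For $M=0$ we use the theorem of Bezrukavnikov and Finkelberg [BF]. It says that $A=E[\check G\times\Sigma]$, where $\Sigma=\operatorname{Spec}Z$ is the Kostant slice. Moreover $A_\hbar$ is the standard quantization of the symplectic variety $\check G\times\Sigma$, and the map from $\operatorname{Sym}\check{\mathfrak g}$ is its moment map.

**Proposition 3.**

(a) *$\operatorname{Ext}^i(\theta,V*\theta)$ is pure of weight $i$, and $\operatorname{Ext}^*(\theta,V*\theta)$ is free of finite rank over $Z$. The algebra $A_\hbar$ is a flat deformation of $A$.*

(b) *$A$ is a commutative domain, with a Poisson bracket of degree $-2$. There is an isomorphism of Poisson $\check G$-algebras*
$$A\otimes_Z\mathbb K\simeq E[\check G\times\Sigma]\otimes_Z\mathbb K=E[\check G]\otimes\mathbb K,$$
*compatible with the maps from $\operatorname{Sym}\check{\mathfrak g}$. For each $\lambda\in X_*(T)$ this algebra contains $u_\lambda\ne0$ with $\{u_\lambda,\varphi\}=(\partial_\lambda\varphi)u_\lambda$ for all $\varphi\in\mathbb K$.*

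(c) *There is a functor $\operatorname{Loc}$ from $\mathcal C$, with morphisms $\operatorname{Ext}^*$, to finite-dimensional $\mathbb K$-vector spaces such that*
$$\operatorname{Ext}^*(K,K')\otimes_Z\mathbb K=\operatorname{Hom}(\operatorname{Loc}K,\operatorname{Loc}K').$$
*There are natural isomorphisms $\operatorname{Loc}(V*K)\simeq V\otimes\operatorname{Loc}K$, compatible with tensor products in $V$.*

*Proof.* (a) The complex $V*\theta$ is pure, and it is equivariant for a $\mathbb G_m$-action contracting $Y$ to $0$. So its costalk at $0$ is pure. The spectral sequences computing the $G$-equivariant and $(G\times\mathbb G_m)$-equivariant cohomology of this costalk degenerate for weight reasons. This proves (a).

We prove (b) and (c) by comparison with the case $M=0$.

*Step 1: localization.* Put $\hat T=T\times\mathbb G_m$, and let $R$ be the local ring of $E[\mathfrak t][\hbar]$ at $(\hbar)$. For a $\hat T$-equivariant object $K$ of the Weil category, put $\operatorname{Loc}K=R\otimes H^*_{\hat T}(K_0)$, where $K_0$ is the stalk at $0$.

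By (K1), the origin is the only $T$-fixed point of $Y$. By the localization theorem, $K\to K_0\otimes\theta$ becomes an isomorphism after tensoring Ext groups with $R$. Hence
$$\operatorname{Loc}(t^\lambda K)=D_\lambda\otimes_R\operatorname{Loc}K,\qquad D_\lambda:=\operatorname{Loc}(t^\lambda\theta).$$
The sheaf $t^\lambda\theta$ has rank one on a linear subspace of $Y$ of dimension $\sum_j|\langle\nu_j,\lambda\rangle|$. So $D_\lambda$ is an $R$-bimodule, free of rank one and of parity $\langle\eta,\lambda\rangle$. With a suitable normalization of $\hbar$, its two $R$-actions differ by translation by $\hbar\lambda$.

The $T$-fixed points of $\mathrm{Gr}_G$ are the $t^\lambda$. Localizing there gives
$$\operatorname{Loc}(\mathcal F*K)=\bigoplus_\lambda\big(R\otimes H^*_{\hat T}(\mathcal F_{t^\lambda})\big)\otimes_RD_\lambda\otimes_R\operatorname{Loc}K.\tag{5}$$
We insert the usual sign that makes (5) natural for morphisms of all degrees.

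The fixed points of the convolution variety are the pairs $(t^\lambda,t^\mu)$. Localizing there shows that the associativity constraint in (5) is the product of two maps. The first involves only stalks on $\mathrm{Gr}_G$ and does not depend on $M$. The second is the multiplication $D_\lambda\otimes D_\mu\to D_{\lambda+\mu}$.

*Step 2: there are generators $x_\lambda\in D_\lambda$ with $x_\lambda x_\mu=x_{\lambda+\mu}$.* Split $M$ into $T$-stable symplectic planes with weights $\pm\nu_j$. On $T(F)$, first use the square root of the determinant extension obtained by multiplying the square roots for these planes. In this extension the $t^\lambda$ commute.

For one plane and its torus $\mathbb G_m$, take the powers of one odd generator. The Künneth formula then gives generators with $x_\lambda x_\mu=\pm x_{\lambda+\mu}$. Generators from different planes anticommute, so the commutator of $x_\lambda$ and $x_\mu$ is
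$$(-1)^{\sum_{i\ne j}\langle\nu_i,\lambda\rangle\langle\nu_j,\mu\rangle}.$$
This equals the sign (1). Passing to $\mathcal L$ multiplies the commutator by (1). So for $\mathcal L$ the $x_\lambda$ commute, and we can adjust their signs as required.

*Step 3: comparison.* The $x_\lambda$ identify (5), with its associativity constraint, with the same formula for $M=0$, apart from Koszul signs. These signs involve only the parities $\langle\eta,\lambda\rangle$ and $\langle2\rho,\lambda\rangle$, so they are bimultiplicative functions on $\pi_1(G)$. We choose the cocycle in §2 to cancel them.

It follows that the ring $\bigoplus_V\operatorname{Loc}(V*\theta)\otimes V^*$ is independent of $M$, compatibly with morphisms in the Satake category. By (a) and localization, it contains $A_\hbar$, and its reduction modulo $\hbar$ is $A\otimes_Z\mathbb K\supset A$. This gives the isomorphism in (b). For $u_\lambda$, take a nonzero element of the summand indexed by $\lambda$ in (5).

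The same argument without loop rotation proves (c). ∎

## 5. The theta sheaf generates

**Proposition 4.** *Every simple perverse sheaf $K\in\mathcal C$ is a summand of a shift of some $V*\theta$.*

*Proof.* Dominant coweights generate $X_*(T)$. So there are dominant $\lambda,\lambda'$ with $a(K)+\bar\lambda=\bar\lambda'$. Let $V,V'$ be the corresponding irreducible representations. By Lemmas 1 and 2, $V*K$ has a summand $K'\ne0$ which is also a summand of a shift of $V'*\theta$. By (4) and Proposition 3(a), $\operatorname{Ext}^*(K',K')$ is torsion-free over $Z$. Hence $\operatorname{Loc}K'\ne0$.

Choose $i:K'\to V*K$ and $\pi:V*K\to K'$ with $\pi i=1$. By adjunction they give maps
$$K\longrightarrow V^**K'\longrightarrow K.$$
The composite is a scalar, because $K$ is simple. Apply $\operatorname{Loc}$, and write $i_\alpha,\pi_\alpha$ for the components of $i,\pi$ in a basis of $V$. The trace of the composite is
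$$\sum_\alpha\operatorname{tr}(i_\alpha\pi_\alpha)=\operatorname{tr}\sum_\alpha\pi_\alpha i_\alpha=\dim\operatorname{Loc}K'\ne0.$$
So the scalar is nonzero. Thus $K$ is a summand of $V^**K'$, and hence of a shift of $(V^*\otimes V')*\theta$. ∎

**Corollary 5.** *There is an equivalence $\mathcal C\simeq\mathrm{Perf}^{\check G}(A)$ sending $\theta$ to $A$. It turns Hecke functors into tensor product over $\operatorname{Sym}(\check{\mathfrak g}[-2])$.*

*Proof.* We use Deligne's formality argument, as in [BF, §6]. Frobenius weights grade the Hom complexes between the objects $V*\theta$, compatibly with composition. By Proposition 3(a), the part of weight $i$ has cohomology only in degree $i$.

Graded complexes with this property form an ordinary category, closed under tensor product, on which taking cohomology is an equivalence. So the dg category of the $V*\theta$ is formal. The same argument applies simultaneously to the Satake category and to the action bifunctor. Now use (4), and pass to thick envelopes using Proposition 4. ∎

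It remains to determine $\check M:=\operatorname{Spec}A$. At this point we do not know that $A$ is finitely generated.

## 6. The group $H$ and the $\mathfrak{sl}_2$-triple

Let $\tilde G=\check G\times\mathbb G_m$, where $s\in\mathbb G_m$ acts on $A^j$ by $s^j$. Let $\mathcal P$ be the tensor category of finitely generated projective $\tilde G$-equivariant $A$-modules. By Corollary 5, it is equivalent to the category of semisimple complexes in $\mathcal C$. The algebra in this section is modelled on Magid's theorem on equivariantly simple algebras and on [OS].

### 6.1. The closed orbit

Since $A^{\tilde G}=E$, there is a largest proper $\tilde G$-stable ideal $\mathfrak m\subset A$. The algebra $D=A/\mathfrak m$ has countable dimension over the uncountable field $E$, so it has an $E$-point $x$. Let $\tilde H$ be the stabilizer of $x$. We claim that $D=E[\tilde G/\tilde H]$.

The orbit map embeds $D$ in $E[\tilde G]$. Choose a finitely generated stable subalgebra $D'\subset D$ with the same fraction field. Then $\operatorname{Spec}D'$ has the dense orbit $\tilde G/\tilde H$. The ideal of the boundary generates the unit ideal in $D$, hence in every sufficiently large finitely generated stable subalgebra $D''$. The resulting map $\operatorname{Spec}D''\to\tilde G/\tilde H$ is equivariant and birational, so it is an isomorphism. This proves the claim.

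By Matsushima's criterion, $\tilde H$ is reductive. Since $\mathfrak m\supset Z^{>0}$, we have $D^{\check G}=E$. Hence the projection $\epsilon:\tilde H\to\mathbb G_m$ is surjective. Let $H$ be its kernel.

The fibre functor $\mathcal P\to\mathrm{Rep}\,\tilde H$ at $x$ is full, by projectivity and reductivity. It kills no nonzero object, because $A$ is a domain. Indecomposable objects of $\mathcal P$ have only scalar endomorphisms, so they have irreducible and pairwise non-isomorphic fibres. Every irreducible representation of $\tilde H$ occurs in some $V\otimes\epsilon^j$.

Thus irreducible representations of $\tilde H$ correspond bijectively to the complexes $K[-i]$ with $K$ simple perverse. We call $i$ the *perverse degree* of the representation. Tensoring with $\epsilon$ raises it by one.

### 6.2. The grading

Take the ample determinant line bundle on $\mathrm{Gr}_G$ attached to a faithful representation. Use the corresponding invariant form to identify $\check{\mathfrak g}^*$ with $\check{\mathfrak g}$. Under derived Satake, the first Chern class of this bundle acts by the tautological endomorphism of $V\otimes\operatorname{Sym}\check{\mathfrak g}$ ([BF]; see also [Me, Appendix B]).

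So on the fibre $V$ of $V*\theta$ it acts by the element $e\in\check{\mathfrak g}$ which is the image of $x$ under the moment map. We have $\operatorname{Ad}_g(e)=s^2e$ for $(g,s)\in\tilde H$, and therefore $e$ is nilpotent.

Extend $e$ to a triple $(e,h,f)$ and put $\varpi(s)=(s^h,s)$. The group of all $(g,s)$ with $\operatorname{Ad}_g(e)=s^2e$ has Levi subgroup $Z_{\check G}(e,h,f)\times\varpi(\mathbb G_m)$. Since $\tilde H$ is reductive, we may choose the triple so that this Levi subgroup contains $\tilde H$.

Relative hard Lefschetz for $V*\theta$ says that the grading of $V$ by perverse degree splits the Jacobson–Morozov filtration of $e$. The grading by $h$ splits it too, and both gradings are $\tilde H$-stable. Hence every constituent of $V_i\otimes\epsilon^j$ has perverse degree $i+j$, which is its $\varpi$-weight.

In particular, $\varpi$ fixes every $\tilde H$-invariant vector in every representation of $\tilde G$. A reductive subgroup is the stabilizer of such a vector, so $\varpi(\mathbb G_m)\subset\tilde H$. We conclude that
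$$\tilde H=H\times\varpi(\mathbb G_m),\qquad\text{perverse degree}=\varpi\text{-weight}.$$

### 6.3. The slice

The semisimple perverse sheaves are therefore the objects of $\mathcal P$ whose fibre has $\varpi$-weight $0$. They form a tensor subcategory, which the fibre functor identifies with $\mathrm{Rep}\,H$. Denote the inverse by $W\mapsto\mathrm{IC}_W$, and put
$$B=\bigoplus_{W\in\operatorname{Irr}H}\operatorname{Ext}^*(\theta,\mathrm{IC}_W)\otimes W^*.$$
This is a commutative graded $H$-algebra with $B^0=E$ and $B^{<0}=0$. The assignment $\mathrm{IC}_W\mapsto W\otimes B$ identifies $\mathcal P$, as a tensor category, with finitely generated projective graded $H$-equivariant $B$-modules. Hence
$$\mathcal C\simeq\mathrm{Perf}^H(B),\qquad V*\mathrm{IC}_W\simeq\bigoplus_i\mathrm{IC}_{V_i\otimes W}[-i].\tag{6}$$

The tensor functor $V\mapsto V*\theta$ now defines an $\tilde H$-equivariant $\check G$-torsor on $\operatorname{Spec}B$, trivialized at the origin. The trivialization lifts equivariantly from $B/B^{>n}$ to $B/B^{>n+1}$, because the torsor is smooth and $\tilde H$ is reductive. These lifts converge degree by degree. So this tensor functor is $V\mapsto V\otimes B$, with $V$ graded by $h$. It follows that
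$$A=(E[\check G]\otimes B)^H,\qquad\check M=\check G\times^H\operatorname{Spec}B.\tag{7}$$

## 7. Smoothness

Choose a graded $H$-stable space $N$ of minimal generators of $B$. We shall prove that $B=\operatorname{Sym}N$.

### 7.1. All minimal relations have degree two

**Proposition 6.** *Put $g=\dim G$. Then $\operatorname{Tor}_i^B(E,E)_j=0$ whenever $j-i>3g$, where $j$ is the internal degree.*

*Proof.* By (6), $\operatorname{Ind}\mathcal C$ is the category of all $H$-equivariant dg $B$-modules. Let $I$ be the object corresponding to the augmentation module $E$. Then $\operatorname{RHom}(\mathrm{IC}_W,I)=\operatorname{Hom}_H(W,E)$. So $\operatorname{RHom}(K,I)$ is concentrated in degree $0$ for every perverse $K$. In particular, $I$ lies in perverse degrees $\ge0$. We show that it lies in perverse degrees $\le3g$.

Let $\iota:\Omega\to Y$ be a relevant orbit, and let $y\in\Omega$. Let $\Gamma$ be the stabilizer of $y$ in a sufficiently large quotient $G(\mathcal O/t^n)$, and let $\bar\Gamma$ be its image in $G$. The homogeneous fibration $\Omega\to G/\bar\Gamma$ is affine, since its fibres are orbits of a unipotent group.

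The quasi-projective variety $G/\bar\Gamma$ is covered by $g+1$ affine open sets, and hence so is $\Omega$. By Artin vanishing, $\iota_!$ has perverse amplitude in $[-g,0]$, and $\iota_*$ has perverse amplitude in $[0,g]$.

On equivariant twisted complexes on $\Omega$, the costalk at $y$, shifted by $\dim\Omega$, is t-exact and conservative. It is corepresented by an object $\Pi$, the $!$-average of a shifted skyscraper at $y$. The stalks of $\Pi[-\dim\Omega]$ are the homology of $\Gamma$, because the twist is trivial on $\Gamma^\circ$ for a relevant orbit. The reductive quotient of $\Gamma$ has dimension $\le g$. So $\Pi$ lies in perverse degrees $[-g,0]$.

Hence $\iota_!\Pi$ lies in perverse degrees $[-2g,0]$, and
$$\operatorname{RHom}(\Pi,\iota^!I)=\operatorname{RHom}(\iota_!\Pi,I)$$
lies in degrees $[0,2g]$. Thus $\iota^!I$, which is bounded below, lies in perverse degrees $\le2g$. So $\iota_*\iota^!I$ lies in perverse degrees $\le3g$.

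The object $I$ is the colimit of its $!$-restrictions to the finite levels. Each of these is a finite extension of objects $\iota_*\iota^!I$, since each level contains finitely many relevant orbits. So $I$ lies in perverse degrees $\le3g$.

Finally, the functor $-\otimes^L_BE$ sends $\mathrm{IC}_W$ to $W$ and commutes with colimits, so it is t-exact. Therefore $E\otimes^L_BE$ lies in degrees $\le3g$. Its cohomology in degree $n$ is $\bigoplus_{j-i=n}\operatorname{Tor}_i^B(E,E)_j$. ∎

The next step is a characteristic-zero form of an argument of Avramov and Peeva [AP]. Resolve $B$ by a minimal free graded-commutative dg algebra. It has generators $N$ in homological degree $0$, the minimal relations in homological degree $1$, and so on. By minimality, $\operatorname{Tor}^B(E,E)$ is free graded-commutative on these generators, with homological degrees raised by one [Av, §§6–7].

So a minimal relation of internal degree $c$ gives $\operatorname{Tor}^B_{2m}(E,E)_{mc}\ne0$ for every $m$. Proposition 6 then gives $m(c-2)\le3g$ for every $m$, so $c=2$. We obtain
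$$B=\operatorname{Sym}N/(\mathcal R),\qquad\mathcal R\subset\operatorname{Sym}^2(N^1).\tag{8}$$

### 7.2. A lemma on valuations

**Lemma 7.** *Let $v$ be a $\check G$-invariant discrete valuation of $\operatorname{Frac}A$ over $E$, nonnegative on $A$. If $v(\{a,a'\})\ge v(a)+v(a')$ for all $a,a'$, then $v$ is trivial.*

*Proof.* Extend $v$ to the finite extension $\operatorname{Frac}(A\otimes_Z\mathbb K)$. The inequality says that the bracket is a logarithmic derivation in each variable. It persists in the extension, because the extension is tame and logarithmic derivations extend to tame extensions.

Applying it to $u_\lambda$ gives $v(\partial_\lambda\varphi)\ge v(\varphi)$ for all $\varphi\in E[\mathfrak t]$ and all $\lambda$. Every nonzero polynomial has an iterated derivative which is a nonzero constant. So $v(\varphi)\le0$ for all $\varphi\ne0$.

If $v$ is nontrivial, then $\{a\in A:v(a)>0\}$ is a nonzero $\check G$-stable ideal. It generates the unit ideal of $E[\check G]\otimes\mathbb K$. Taking invariants, we find that it contains a nonzero element of $Z\subset E[\mathfrak t]$. This is a contradiction. ∎

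### 7.3. There are no relations

Let $X\subset N^1$ be the smallest subspace with $\mathcal R\subset\operatorname{Sym}^2X$. It is $H$-stable. By (8),
$$B=B'\otimes B'',\qquad B'=\operatorname{Sym}X/(\mathcal R),$$
where $B''$ is a positively graded polynomial ring. Through (7), the degree in $B'$ defines a second $\check G$-invariant grading $A=\bigoplus_{w\ge0}A_{(w)}$. We call $w$ the *order*.

The algebra $A$ is generated by $A_{(0)}$ and $A_{(1)}$. Its fibre at each closed point of $\operatorname{Spec}A_{(0)}$ is $B'$.

*There is no nonzero derivation of $A$ of negative order.* Such a derivation must have order $-1$ and kill $A_{(0)}$. On each fibre it is given by a linear form on $X$ whose contraction with $\mathcal R$ is zero. This form vanishes by minimality of $X$. The ring $A_{(0)}$ is reduced and of countable dimension over $E$, so its $E$-points are dense. Hence the derivation is zero.

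*The bracket has no component of negative order.* Let $\pi_j$ be its component of order $j<0$. If $a\in A_{(w)}$, then $\pi_j(a,-)$ is a derivation of order $j+w$. Taking $w=0$ and $w=1$ shows that $\pi_j=0$ for $j<-1$, and that $\pi_{-1}$ is determined by an $A_{(0)}$-bilinear map
$$A_{(1)}\times A_{(1)}\to A_{(1)}.$$
By $\check G$-equivariance, this map is determined by its restriction over the base point of $\check G/H$. That restriction is a $B''$-bilinear map
$$(X\otimes B'')\times(X\otimes B'')\to X\otimes B''$$
of degree $-2$. It sends $X\times X$ to degree $0$, but $X\otimes B''$ lies in degrees $\ge1$. So $\pi_{-1}=0$.

Since $A$ is a domain, the lowest order of an element is a valuation. We have just shown that it satisfies the hypotheses of Lemma 7. It is therefore trivial, so $X=0$ and
$$B=\operatorname{Sym}N.$$
By Proposition 3(b), $A$ has transcendence degree $\dim G+\operatorname{rk}G$. Hence $N$ is finite-dimensional, and $\check M=\check G\times^HN^*$ is a smooth affine variety of that dimension.

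### 7.4. The dual is hyperspherical

By Proposition 3(b), the Poisson bivector of $\check M$ is generically nondegenerate. Suppose that its top exterior power vanishes along a prime divisor. This divisor is stable under $\check G$ and under all Hamiltonian vector fields. Its valuation then contradicts Lemma 7. So $\check M$ is symplectic.

Proposition 3(b) also shows that $\check M\to\check{\mathfrak g}^*$ is a moment map and that the generic stabilizer is trivial. The invariant rational functions form the field $\operatorname{Frac}Z$, so they Poisson commute. The moment image contains the nilpotent element $e$.

Neutrality has two parts. The first asks that the grading on the closed orbit come from an $\mathfrak{sl}_2$-triple through $e$ commuting with $H$. This was shown in §6.2. The second asks that the symplectic normal space
$$S=(\check{\mathfrak g}x)^\perp/\big(\check{\mathfrak g}x\cap(\check{\mathfrak g}x)^\perp\big)$$
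have its linear coordinates in degree $1$. These coordinates have degrees $\ge1$, because $S$ is a subspace of the normal space $N^*$. The symplectic form pairs degrees with sum $2$. So all these degrees are $1$.

The moment map identifies $\check{\mathfrak g}x\cap(\check{\mathfrak g}x)^\perp$ with $\check{\mathfrak g}_e/\mathfrak h$, and the symplectic form identifies $N^*/S$ with its dual. Thus $N\simeq S\oplus\check{\mathfrak g}_e/\mathfrak h$, with the grading stated in Theorem A. Counting dimensions gives
$$\dim S=2\dim H+\operatorname{rk}G-\dim\check{\mathfrak g}_e.\tag{9}$$

Together with (6), this proves parts (1)–(3) of Theorem A, except for the connectedness of $H$.

## 8. Identification of the dual

### 8.1. End of the proof of Theorem A

Each operation defining $J$ in §3.3 is the trace of a sheaf operation, and (2) holds over every finite extension of $\mathbb F_q$. So (2) is an identity between virtual sums of Frobenius eigenvalues.

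Replace each eigenvalue of weight $w$ by $(-u)^w$. A pure complex of weight $0$ over a point then becomes its Poincaré polynomial in $u$, and $\zeta$ becomes a sign character. The leading coefficients in (3) are traces on rank-one complexes, so they remain nonzero.

By (6), we obtain an $E[u^{\pm1}]$-linear map $J$ from the character ring of $H\times\mathbb G_m$ to formal series in $z$. By (3), every nonzero element is sent to a series with a largest exponent. Restriction of $V$ along $(y,u)\mapsto y\,u^h$ corresponds under $J$ to multiplication by the character of $V$ at
$$\zeta_0\,z\,u^{2\rho_L},\qquad z\in\check T_M,$$
for a fixed $\zeta_0\in\check T$ with $\zeta_0^2=1$.

Let $\mathcal Z\subset(\check G/\!\!/\check G)\times\mathbb G_m$ be the irreducible closed subvariety formed by the classes of the points $(\zeta_0zu^{2\rho_L},u)$. Considering largest exponents shows that the character ring of $H\times\mathbb G_m$ is a torsion-free $E[\mathcal Z]$-module. The map $H/\!\!/H\to\check G/\!\!/\check G$ is finite. So every irreducible component of $(H/\!\!/H)\times\mathbb G_m$ maps onto $\mathcal Z$.

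In particular $(1,1)\in\mathcal Z$, which gives $\zeta_0\in\check T_M$. It also follows that every component of $H$ contains a semisimple element conjugate in $\check G$ to $1$. Hence $H$ is connected.

Let $T_H$ be a maximal torus of $H$. The tori $\{(yu^h,u):y\in T_H\}$ and $\{(zu^{2\rho_L},u):z\in\check T_M\}$ both have image $\mathcal Z$, so they are conjugate. We may therefore assume that $T_H=\check T_M$ and $h-2\rho_L\in X_*(\check T_M)$.

Consider the trace form of a faithful representation of $\check G$. The element $h=[e,f]$ is orthogonal to $\mathfrak h$. The element $2\rho_L$ is orthogonal to the centre of $\operatorname{Lie}\check L$. The form is positive definite on cocharacters, so $h=2\rho_L$. Triples with the same semisimple element are conjugate in $Z_{\check G}(\check T_M)$, so we may take $e$ principal in $\check L$. This completes the proof of Theorem A. ∎

### 8.2. Proof of Theorem B

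(1) Write $M=M'\otimes M''$ with $M'$ symplectic and $M''$ orthogonal. The weights are $\pm\varepsilon_i\pm\varepsilon_j'$, so $M$ is anomaly-free with $\eta=0$.

Take $v_1=x_1\otimes y_1$, the product of highest weight vectors. Then
$$U_1=x_1\otimes y_1^\perp+M'\otimes y_1,$$
and $M_1$ is the analogous representation with $(n,m)$ replaced by $(n-1,m-1)$. Hence $r=\min(m,n)$ and $\chi_i=\varepsilon_i+\varepsilon'_i$. All the numbers $\langle\chi_i,\alpha^\vee\rangle$ occurring in the proof of (K3) equal $1$, and (K1)–(K3) hold for every odd $p$.

We have $\check G=\mathrm{SO}_b\times\mathrm{SO}_{b+2d+1}$. By Theorem A(4), $H$ has as maximal torus the diagonally embedded maximal torus of $\mathrm{SO}_b$. Also $e$ lies in the second factor and has Jordan type $(2d+1,1^b)$.

The centralizer of $e$ in $\mathfrak{so}_{b+2d+1}$ consists of $\mathfrak{so}_b$ in $h$-weight $0$, a copy of $E^b$ in weight $2d$, and lines in weights $2,6,\dots,4d-2$. Since $b+d=m+n$, formula (9) becomes
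$$\dim S=2(\dim H-\dim\mathrm{SO}_b).$$
The projection $H\to\mathrm{SO}_b$ is injective on a maximal torus, hence injective. Therefore $H\simeq\mathrm{SO}_b$ and $S=0$. Its weights show that the other projection is the standard embedding. Theorem A(2) now gives the stated description.

(2) The four representations contain respectively $4,6,8,12$ copies of the standard representation of a root $\mathrm{SL}_2$, and no larger irreducible ones. So they are anomaly-free.

The space $U_1$ has dimension $4,10,16,28$, so it is Lagrangian. Thus $r=1$, the weight $\chi_1$ is primitive, and $L$ has type $\varnothing$, $2A_2$, $A_5$, $E_6$. The corresponding nilpotent elements have $\dim\check{\mathfrak g}_e=9,11,12,13$, which equals $\operatorname{rk}G+6$ in each case.

Formula (9) gives $\dim S=2\dim H-6$. Since $H$ has rank one, we get $\dim H=3$ and $S=0$. The generator $\chi_1$ of $X_*(\check T_M)$ has weights $0,\pm1$ on $\check{\mathfrak g}$, so $H=\mathrm{PGL}_2$. ∎
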